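\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\usepackage{enumitem}

\setlist{topsep=4pt,itemsep=3pt,leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cX}{\mathcal X}
\numberwithin{equation}{section}

\title{The existence of Einstein metrics on four-manifolds\\ is undecidable}
\author{Claude}
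\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a closed smooth $4$-manifold admits an Einstein metric. Moreover, no effectively checkable list of obstructions to Einstein metrics in dimension four can be complete.

Fix a large integer $k$. To each word in a group with unsolvable word problem, we associate a $4$-manifold with the cohomology ring of $k\CP\#(2k+1)\CPb$ and without nontrivial finite covers. If the word is trivial, the manifold is diffeomorphic to this connected sum, so it carries one of the Einstein metrics recently found by Ozuch. Otherwise, no manifold of its homotopy type carries an Einstein metric of any sign, a Ricci soliton, or even a metric whose Ricci curvature is within five percent of a constant.

The proof hides a large hyperbolic $4$-manifold in the fundamental group, at a cost in Euler characteristic which does not depend on its volume. A barycenter map to a tree of hyperbolic spaces then recovers all of this volume.
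\end{abstract}

\section{Introduction}\label{sec:introduction}

The Einstein equation for a Riemannian metric $g$ and a constant $\lambda$ is
\begin{equation}\label{eq:einstein}
 \Ric(g)=\lambda g.
\end{equation}
On a closed oriented $4$-manifold $M$, it interacts with the Euler characteristic $\chi$ and the signature $\tau$ through the identity
\begin{equation}\label{eq:GB}
 2\chi(M)+3\tau(M)=\frac1{4\pi^2}\int_M\Bigl(2|W_g^+|^2+\frac{S_g^2}{24}-\frac{|\Ric_g^\circ|^2}{2}\Bigr)dV_g,
\end{equation}
where $W_g^+$, $S_g$ and $\Ric^\circ_g$ are the self-dual Weyl, scalar and trace-free Ricci curvatures. The basic existence problem of the subject \cite{Bes87,LeB26} is:
\begin{quote}
\emph{Which closed $4$-manifolds admit an Einstein metric?}
\end{quote}
In dimensions two and three, \eqref{eq:einstein} means constant curvature, and the corresponding question is answered by an algorithm, thanks to geometrization, see \cite{Kup19}. We show that there is no such answer in dimension four.

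A PL $4$-manifold has a unique smoothing up to diffeomorphism, so a closed smooth $4$-manifold is specified by a finite triangulation.

\begin{theorem}\label{thm:main}
There is no algorithm which, given a triangulated closed oriented $4$-manifold, decides whether it admits an Einstein metric.
\end{theorem}

\subsection{Known obstructions, known examples and the precise result}

The classical obstructions to \eqref{eq:einstein} in dimension four are of three kinds.
\begin{itemize}
\item Identity \eqref{eq:GB} gives the Hitchin-Thorpe inequality $2\chi\geqslant3|\tau|$ \cite{Hit74,Tho69}.
\item A large fundamental group can force the volume term of \eqref{eq:GB} to be large. Gromov measured this by the simplicial volume \cite{Gro82}. Sambusetti \cite{Sam98} used maps of nonzero degree to locally symmetric spaces and the theorem of Besson-Courtois-Gallot \cite{BCG95}, see also \cite{Kot12}.
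\item LeBrun's Seiberg-Witten estimates give obstructions which depend on the smooth structure \cite{LeB96,LeB01}.
\end{itemize}

On the side of existence, write
\[
 X_{p,q}:=p\CP\#q\CPb,\qquad\text{so that}\qquad(2\chi+3\tau)(X_{p,q})=4+5p-q.
\]
The classical Einstein metrics on these manifolds all have $p+q\leqslant9$. Ozuch \cite[Theorem~1.1]{Ozu26} proved that $X_{k,2k+1}$ and $\#_k(\mathbb S^2\times\mathbb S^2)$ admit Einstein metrics with $\lambda>0$ for every $k\geqslant2$. Independently, Li-Sun \cite[Theorem~1.2]{LS26} proved that a closed simply connected $4$-manifold with an effective $\mathbb T^2$-action admits a toric Einstein metric if and only if $\chi\geqslant3|\tau|$. In particular,
\begin{equation}\label{eq:existence}
 X_{p,q}\ \text{admits an Einstein metric if}\ p\leqslant q\leqslant2p+1.
\end{equation}
The spin family was also constructed in \cite{BL26,CS26}.

These metrics are the positive instances of our decision problem. The negative instances are given by the following statement.

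\begin{theorem}\label{thm:family}
There are a finitely presented group $G$ with unsolvable word problem and an integer $c$ with the following property. Let $p\geqslant c$ and $q\geqslant p+c$. Then an algorithm associates to each word $w$ in the generators of $G$ a triangulated closed connected oriented $4$-manifold $M_w$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M_w$ has the integral cohomology ring of $X_{p,q}$, and $\pi_1(M_w)$ has no nontrivial finite quotient,
\item if $w=1$ in $G$, then $M_w$ is diffeomorphic to $X_{p,q}$, and
\item if $w\neq1$ in $G$, then no closed smooth $4$-manifold homotopy equivalent to $M_w$ admits an Einstein metric.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows from the case $(p,q)=(k,2k+1)$ and Ozuch's theorem. By \eqref{eq:existence}, the problem remains undecidable when the cohomology ring is prescribed to be that of any $X_{p,q}$ with $p\geqslant c$ and $p+c\leqslant q\leqslant2p+1$. Up to orientation, this is the whole non-spin range of Li-Sun outside a strip of bounded signature.
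\medskip

\noindent\emph{Obstructions.} The closed $4$-manifolds without Einstein metrics cannot be enumerated by an algorithm. So any collection of obstructions which can be certified by finite computations misses some of them. If ZFC is consistent, there is one for which nonexistence cannot be proved in ZFC (Corollary~\ref{cor:obstructions}).
\medskip

\noindent\emph{Weaker equations.} The phenomenon does not come from asking for an exact solution. For $(p,q)=(k,2k+1)$ with $k$ large, the manifolds in (c) carry no metric whose Ricci eigenvalues lie within $\frac{|\lambda|}{20}$ of a constant $\lambda$, and no Ricci soliton. These existence problems are therefore undecidable as well (Corollary~\ref{cor:pinched}).
\medskip

\noindent\emph{Earlier undecidability results.} Markov \cite{Mar58} proved that the homeomorphism problem for $4$-manifolds is unsolvable, using the theorem of Adian and Rabin on finitely presented groups. Together with Myers' theorem and the metrics above, his construction readily shows that the existence of an Einstein metric \emph{with $\lambda>0$} is undecidable. The difficulty in Theorem~\ref{thm:main} is to exclude $\lambda<0$, where an infinite fundamental group is no obstruction. Nabutovsky \cite{Nab95} brought undecidability to the study of Einstein metrics, relating existence and uniqueness in dimensions at least five. In those dimensions, Nabutovsky-Weinberger \cite{NW00} made a nontrivial word force a large simplicial volume. We borrow from them the idea of tying a word to a lower bound for the volume.

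\subsection{The hidden hyperbolic manifold}\label{subsec:hidden}

Let $Y=\mathbb H^4/\Gamma$ be a closed connected oriented hyperbolic $4$-manifold, and let $\gamma_1,\dots,\gamma_r$ be nontrivial elements of $\Gamma$. Given a group $B$ and an element $b\in B$, take $2r$ copies $(B_i,b_i)$, $(B_i',b_i')$ of $(B,b)$, and set
\begin{equation}\label{eq:Pi}
 \Pi:=\bigl(\Gamma*B_1*B_1'*\dots*B_r*B_r'\bigr)\big/\langle\!\langle\gamma_i^{-1}b_ib_i':1\leqslant i\leqslant r\rangle\!\rangle.
\end{equation}
We write $[Y]_\Pi\in H_4(\Pi;\mathbb Z)$ for the image of the fundamental class of $Y$.

If $B$ is trivial and the $\gamma_i$ generate $\Gamma$, then $\Pi$ is trivial. As soon as $b\neq1$, however, the class $[Y]_\Pi$ retains the whole volume of $Y$.

\begin{theorem}\label{thm:volume}
Assume that $b\neq1$. Let $M$ be a closed connected oriented $4$-manifold, and let $\rho:\pi_1(M)\to\Pi$ be a homomorphism with $\rho_*[M]=[Y]_\Pi$. Then every metric $g$ on $M$ with $\Ric(g)\geqslant-3g$ satisfies
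\[
 \Vol(M,g)\geqslant\Vol(Y)=\frac{4\pi^2}{3}\chi(Y).
\]
\end{theorem}

For $r=0$, this is the inequality of \cite{BCG95} for maps $M\to Y$ of degree one. That inequality cannot be applied to our manifolds: $\Gamma$ is residually finite, so by Theorem~\ref{thm:family}(a) every map $M_w\to Y$ is null-homotopic.

\subsection{Strategy and ingredients}

The manifold $M_w$ has fundamental group \eqref{eq:Pi}, where $B$ is trivial if $w=1$ and $b\neq1$ if $w\neq1$. In the second case, \eqref{eq:GB} and Theorem~\ref{thm:volume} show that an Einstein metric requires
\begin{equation}\label{eq:obstruction}
 (2\chi+3\tau)(M_w)\geqslant2\chi(Y).
\end{equation}
In the first case we want $M_w\approx X_{k,2k+1}$, for which the left-hand side is $3k+3$. Since $M_w$ is built from $Y$, we cannot expect $\chi(Y)$ to be much larger than $2k$. So \eqref{eq:obstruction} can only fail by a factor of about $\frac43$, and both sides have to be controlled accurately.
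\medskip

\noindent\emph{Few generators.} Each relation in \eqref{eq:Pi} increases the Euler characteristic. We take for $Y$ a cyclic cover of high degree of an algebraically fibered hyperbolic manifold \cite{JNW21}, so that $r$ stays fixed while $\chi(Y)\to+\infty$ (Section~\ref{sec:setup}).
\medskip

\noindent\emph{The standard smooth structure.} Killing the generators of $\Gamma$ by surgery gives a simply connected manifold which could be exotic, whereas \eqref{eq:existence} concerns the standard smooth structure. By Wall's theorem \cite{Wal64}, it becomes standard after some number of stabilizations. We show that this number can be chosen independently of the degree of the cover (Section~\ref{sec:dissolution}).
\medskip

\noindent\emph{The sharp volume estimate.} For $b\neq1$, the group $\Pi$ acts on a CAT$(-1)$ space made of copies of $\mathbb H^4$ and of trees. The action need not be proper and the space need not be locally compact. We check that the barycenter method of \cite{BCG95,BCG99} still applies, with the same constant (Section~\ref{sec:volume}).
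\medskip

Section~\ref{sec:proof} assembles the proof. Section~\ref{sec:questions} describes the cases which remain open, and Appendix~\ref{sec:appendix} contains two elementary estimates.

\section{Algebraic and topological setup}\label{sec:setup}

Manifolds are smooth and oriented, and $\approx$ denotes an orientation-preserving diffeomorphism. We use two standard facts, see \cite[Section~5.2]{GS99}. Homotopic links of circles in a $4$-manifold are isotopic. Surgery on a null-homotopic circle is a connected sum with $\mathbb S^2\times\mathbb S^2$ or with $X_{1,1}$, and
\begin{equation}\label{eq:absorb}
 X_{1,1}\#(\mathbb S^2\times\mathbb S^2)\approx X_{2,2}.
\end{equation}

\subsection{The test groups}

By the Novikov-Boone theorem, some finitely presented group has unsolvable word problem, see \cite{Mil92}. By Bridson \cite{Bri98}, every finitely presented group embeds in a finitely presented group without nontrivial finite quotients. We may therefore fix a finitely presented group $G$, with generators $x_1,\dots,x_l$, which has unsolvable word problem and no nontrivial finite quotient.

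For a word $w$ in the $x_i$, let $B_w$ be obtained from $G$ by adding three generators $\mathsf a,\mathsf b,\mathsf c$ and the relations
\begin{equation}\label{eq:rabin}
\begin{aligned}
 \mathsf a^{-1}\mathsf b\mathsf a&=\mathsf c^{-1}\mathsf b^{-1}\mathsf c\mathsf b\mathsf c,&
 \mathsf a^{-2}\mathsf b^{-1}\mathsf a\mathsf b\mathsf a^2&=\mathsf c^{-2}\mathsf b^{-1}\mathsf c\mathsf b\mathsf c^2,\\
 \mathsf a^{-3}[w,\mathsf b]\mathsf a^3&=\mathsf c^{-3}\mathsf b\mathsf c^3,&\qquad
 \mathsf a^{-3-i}x_i\mathsf b\mathsf a^{3+i}&=\mathsf c^{-3-i}\mathsf b\mathsf c^{3+i}\quad(1\leqslant i\leqslant l).
\end{aligned}
\end{equation}
This is the form of the Adian-Rabin construction given in \cite{Mil92}. The number $n$ of generators and the number $n'$ of relators of $B_w$ do not depend on $w$.

\begin{lemma}\label{lem:groups}
If $w=1$ in $G$, then $B_w$ is trivial. If $w\neq1$ in $G$, then $w\neq1$ in $B_w$. In both cases, $B_w$ has no nontrivial finite quotient.
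\end{lemma}
\begin{proof}
If $w\neq1$, then $G$ embeds in $B_w$ by \cite[Lemma~3.6]{Mil92}. In any quotient of $B_w$ in which $w=1$, the third relation of \eqref{eq:rabin} gives $\mathsf b=1$, and the others then give $\mathsf c=1$, $\mathsf a=1$ and $x_i=1$. This applies to $B_w$ itself if $w=1$ in $G$. It also applies to every finite quotient, since the image of $G$ there is trivial.
\end{proof}

\subsection{Markov's manifolds}

Let $Z_w$ be an oriented $5$-dimensional handlebody with one $0$-handle, $n$ one-handles, $n'$ two-handles attached along the relators of $B_w$, and $n$ further two-handles attached along trivial circles. The framings are arbitrary. Put $Q_w:=\partial Z_w$. The last $n$ handles are Markov's device \cite{Mar58}, and we recall its effect.

\begin{lemma}\label{lem:markov}
We have $\pi_1(Q_w)=B_w$, $\chi(Q_w)=2+2n'$ and $\tau(Q_w)=0$, and the fundamental class of $Q_w$ vanishes in $H_4(B_w;\mathbb Z)$. If $B_w$ is trivial, then $Q_w$ is a connected sum of $n'$ manifolds, each of which is $\mathbb S^2\times\mathbb S^2$ or $X_{1,1}$.
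\end{lemma}
\begin{proof}
The manifold $Z_w$ is obtained from a collar of its boundary by attaching handles of index at least three, so $\pi_1(Q_w)=\pi_1(Z_w)=B_w$. The other three assertions of the first sentence follow from $Q_w=\partial Z_w$ and $\chi(Z_w)=1+n'$.

Assume that $B_w$ is trivial. The last $n$ handles are then attached to a simply connected boundary. Their attaching circles can thus be isotoped so that the $i$-th one runs once over the $i$-th one-handle and misses the other handles. They cancel the one-handles. What remains is a ball with $n'$ two-handles, so $Q_w$ is obtained from $\mathbb S^4$ by $n'$ surgeries on circles.
\end{proof}

\subsection{Hyperbolic manifolds with few generators}\label{subsec:covers}

Jankiewicz-Norin-Wise \cite{JNW21} proved that the reflection group of the compact right-angled $120$-cell in $\mathbb H^4$ has a finite-index subgroup which maps onto $\mathbb Z$ with finitely generated kernel. This property passes to finite-index subgroups. Hence there are a closed connected oriented hyperbolic $4$-manifold $Y_1$ and a surjection $\varphi:\pi_1(Y_1)\to\mathbb Z$ whose kernel is generated by nontrivial elements $\gamma_1,\dots,\gamma_{r-1}$.

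For $m\geqslant1$, let $Y_m\to Y_1$ be the cyclic cover with group $\Gamma_m:=\varphi^{-1}(m\mathbb Z)$. Choose $t$ with $\varphi(t)=1$ and put $\gamma_r:=t^m$. Then
\begin{equation}\label{eq:covers}
 \Gamma_m=\langle\gamma_1,\dots,\gamma_r\rangle,\qquad\tau(Y_m)=0,\qquad\text{and}\qquad\chi(Y_m)=2me,
\end{equation}
where $e:=\frac12\chi(Y_1)$. The signature vanishes because the Weyl tensor does, and $e$ is a positive integer by \eqref{eq:GB} and $\chi\equiv\tau\pmod2$. The number $r$ does not depend on $m$.

\section{A uniform number of stabilizations}\label{sec:dissolution}

Let $V_m$ denote any manifold obtained from $Y_m$ by surgery on $r$ disjoint circles representing $\gamma_1,\dots,\gamma_r$, with any framings. By \eqref{eq:covers}, $V_m$ is simply connected, $\tau(V_m)=0$ and $\chi(V_m)=2me+2r$. The goal of this section is the following statement.

\begin{proposition}\label{prop:dissolution}
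There is $s\geqslant1$, independent of $m$ and of the framings, such that
\[
 V_m\#X_{s,s}\approx X_{j,j},\qquad\text{where}\qquad j=me+r-1+s.
\]
\end{proposition}

We first keep track of the number of handles in Wall's argument \cite{Wal64}.

\begin{lemma}\label{lem:wall}
Let $V$ and $V'$ be closed simply connected $4$-manifolds, joined by a connected oriented cobordism with at most $h$ handles. Then $V\#X_{a,a}\approx V'\#X_{a',a'}$ for some $a,a'\leqslant h+1$.
\end{lemma}
\begin{proof}
Order the handles by index. Since the cobordism is connected, we may cancel those of index $0$ and $5$. If there are $i$ one-handles, the level above them is the connected sum of $V$ with $i$ copies of $\mathbb S^1\times\mathbb S^3$. The same manifold is obtained from $V$ by surgery on $i$ unknotted and unlinked two-spheres. So, changing the cobordism but not its ends, we may replace the one-handles by as many three-handles. Working from $V'$, we replace in the same way the four-handles by two-handles.

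Order the handles again. The level between the two-handles and the three-handles is obtained from $V$, and also from $V'$, by at most $h$ surgeries on circles. These circles are null-homotopic. Adding one copy of $X_{1,1}$ and using \eqref{eq:absorb} gives the result.
\end{proof}

\begin{lemma}\label{lem:cobordism}
There is $h$, independent of $m$ and of the framings, such that $V_m$ and $V_{m+1}$ are joined by a connected oriented cobordism with at most $h$ handles.
\end{lemma}
\begin{proof}
The traces of the surgeries join $V_m$ to $Y_m$ and $Y_{m+1}$ to $V_{m+1}$, with $r$ handles each. Since $\tau(Y_1)=0$, the manifold $Y_1$ bounds a compact connected oriented $5$-manifold. We fix one, and obtain a cobordism from $Y_m$ to $Y_m\sqcup Y_1$ whose number of handles is independent of $m$.

It remains to join $Y_m\sqcup Y_1$ to $Y_{m+1}$. Let $\Sigma\subset Y_1$ be a regular fiber of a map to the circle inducing $\varphi$, and let $U$ be $Y_1$ cut along $\Sigma$. Then $Y_m$ is a cyclic chain of $m$ copies of $U$. Choose a bicollar of one copy of $\Sigma$ in $Y_m$ and a bicollar of $\Sigma$ in $Y_1$, parametrized by $\Sigma\times[-1,1]$ with opposite coorientations. Attach
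\[
 \Sigma\times[-1,1]\times[0,1]\qquad\text{along}\qquad\Sigma\times[-1,1]\times\{0,1\}
\]
to these bicollars in the top of $(Y_m\sqcup Y_1)\times[0,1]$. This is an oriented band sum with fiber $\Sigma$. It cuts both chains open and joins them into a cyclic chain of $m+1$ copies of $U$, which is $Y_{m+1}$. Each handle of a fixed handle decomposition of $\Sigma$ contributes one handle to this cobordism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dissolution}]
Call a manifold \emph{standard} if it is diffeomorphic to some $X_{j,j}$. There are finitely many choices for $V_1$, and each is cobordant to $\mathbb S^4$. By Lemma~\ref{lem:wall}, we may choose $s\geqslant h+1$, with $h$ as in Lemma~\ref{lem:cobordism}, such that $V_1\#X_{s,s}$ is standard for each of them.

Suppose that $V_m\#X_{s,s}$ is standard. Lemmas~\ref{lem:wall} and~\ref{lem:cobordism} give $V_{m+1}\#X_{a',a'}\approx V_m\#X_{a,a}$ with $a'\leqslant s$, and comparing Euler characteristics gives $a=a'+e$. Therefore
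\[
 V_{m+1}\#X_{s,s}\approx V_m\#X_{a,a}\#X_{s-a',s-a'}\approx\bigl(V_m\#X_{s,s}\bigr)\#X_{e,e}
\]
is standard. Thus the same $s$ summands serve at every step of the induction. The value of $j$ is read from the Euler characteristic.
\end{proof}

\section{The volume estimate}\label{sec:volume}

In this section we prove Theorem~\ref{thm:volume}. We use the notation of Section~\ref{subsec:hidden}, with $b\neq1$.

\subsection{A tree of hyperbolic spaces}

Put $A_i:=B_i*B_i'$ and $a_i:=b_ib_i'$. Since $b\neq1$, the element $a_i$ acts on the Bass-Serre tree $T_i$ of this free product as a translation by two edges along an axis. The element $\gamma_i$ acts on $\mathbb H^4$ as a translation by some length $\ell_i>0$ along an axis. Give the edges of $T_i$ length $\ell_i/2$, and parametrize the two axes by arclength, $\alpha_i:\mathbb R\to\mathbb H^4$ and $\alpha_i':\mathbb R\to T_i$, so that
\begin{equation}\label{eq:axes}
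 \gamma_i\alpha_i(t)=\alpha_i(t+\ell_i)\qquad\text{and}\qquad a_i\alpha_i'(t)=\alpha_i'(t+\ell_i).
\end{equation}

Both $\gamma_i$ and $a_i$ have infinite order. Hence $\Pi$ is the fundamental group of a star-shaped graph of groups, with central group $\Gamma$, outer groups $A_i$ and infinite cyclic edge groups. Let $\mathcal T$ be its Bass-Serre tree. Define
\[
 \cX_0:=\Bigl((\Pi\times_\Gamma\mathbb H^4)\sqcup\coprod_{i=1}^r(\Pi\times_{A_i}T_i)\Bigr)\Big/\!\sim,\qquad\text{where}\qquad[\sigma,\alpha_i(t)]\sim[\sigma,\alpha_i'(t)]
\]
for $\sigma\in\Pi$ and $t\in\mathbb R$. By \eqref{eq:axes}, this space consists of one copy of $\mathbb H^4$ or of some $T_i$ for each vertex of $\mathcal T$, with one isometric gluing along a complete geodesic for each edge of $\mathcal T$.

Gluing two CAT$(-1)$ spaces along isometric complete convex subsets gives a CAT$(-1)$ space, in which both embed isometrically \cite[Theorem~II.11.1]{BH99}. By induction, the part of $\cX_0$ over any finite subtree of $\mathcal T$ is CAT$(-1)$, and it embeds isometrically in the part over any larger finite subtree. Any three points lie in one such part, so $\cX_0$ is CAT$(-1)$. So is its completion $\cX$ \cite[Corollary~II.3.11]{BH99}. In particular $\cX$ is contractible, and $\Pi$ acts on it by isometries.

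Let $Y^\circ\subset Y$ be the complement of the closed geodesics of $\gamma_1,\dots,\gamma_r$, an open set of full measure. Let $\cX^\circ\subset\cX$ be the union of the preimages of $Y^\circ$ in all the copies of $\mathbb H^4$. A path can leave a copy of $\mathbb H^4$ only through a lift of one of these geodesics. So a small ball of $\cX$ about a point of $\cX^\circ$ is a hyperbolic ball, $\cX^\circ$ is open, and
\begin{equation}\label{eq:regular}
 \cX^\circ/\Pi=Y^\circ.
\end{equation}

\subsection{The barycenter map}

Let $(M,g)$ and $\rho$ be as in Theorem~\ref{thm:volume}. Fix a point $x_0$ in the universal cover $\widetilde M$, a point $o\in\cX$, and a number $\delta>3$. For $\sigma\in\pi_1(M)$, $x\in\widetilde M$ and $z\in\cX$, put
\[
 \mu_\sigma(x):=e^{-\delta d(x,\sigma x_0)},\qquad u_\sigma(z):=\log\cosh d\bigl(z,\rho(\sigma)o\bigr),\qquad\text{and}\qquad\mathcal B(x,z):=\sum_\sigma\mu_\sigma(x)u_\sigma(z).
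\]
Since $\Ric(g)\geqslant-3g$, Bishop's inequality shows that a ball of radius $R$ contains $O(e^{3R})$ of the points $\sigma x_0$. Moreover $u_\sigma(o)$ grows at most linearly in the word length of $\sigma$, hence in $d(x_0,\sigma x_0)$. So the series converges locally uniformly. Each $u_\sigma$ is nonnegative and $1$-Lipschitz, and
\begin{equation}\label{eq:weights}
 |\mu_\sigma(x)-\mu_\sigma(x')|\leqslant\bigl(e^{\delta d(x,x')}-1\bigr)\mu_\sigma(x).
\end{equation}

\begin{lemma}\label{lem:barycenter}
For each $x\in\widetilde M$, the function $\mathcal B(x,\cdot)$ has a unique minimum point $F(x)$. The map $F:\widetilde M\to\cX$ is $\rho$-equivariant and locally Lipschitz.
\end{lemma}
\begin{proof}
Let $x$ range over a compact set $K$. Then $\mathcal B(x,o)$ is bounded, while $\mathcal B(x,z)\geqslant\mu_1(x)u_1(z)$. So the sets $\{z:\mathcal B(x,z)\leqslant\mathcal B(x,o)\}$ lie in a fixed closed ball about $o$, which is convex. By Lemma~\ref{lem:convexity}(a), every $u_\sigma$ is convex, and $u_1$ is uniformly convex on this ball. Hence there is $\kappa>0$, depending on $K$, such that $\mathcal B(x,\cdot)''\geqslant2\kappa$ along unit-speed geodesics of the ball.

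Evaluating at midpoints shows that minimizing sequences are Cauchy. As $\cX$ is complete, there is a minimum point $F(x)$, and, for $z$ in the ball,
\[
 \mathcal B(x,z)\geqslant\mathcal B(x,F(x))+\kappa\,d(z,F(x))^2.
\]
So the minimum point is unique. Equivariance follows from $\mathcal B(\sigma x,\rho(\sigma)z)=\mathcal B(x,z)$.

Let $x,x'\in K$, $z:=F(x)$ and $z':=F(x')$. Adding the last inequality for $(x,z')$ and for $(x',z)$, and using \eqref{eq:weights}, we get
\[
 2\kappa\,d(z,z')^2\leqslant\sum_\sigma\bigl(\mu_\sigma(x)-\mu_\sigma(x')\bigr)\bigl(u_\sigma(z')-u_\sigma(z)\bigr)\leqslant C_K\,d(x,x')\,d(z,z').\qedhere
\]
\end{proof}

\subsection{The Jacobian}

On the open set $F^{-1}(\cX^\circ)$, the map $F$ is a locally Lipschitz map between Riemannian $4$-manifolds, so it is differentiable almost everywhere.

\begin{proposition}\label{prop:jacobian}
Almost everywhere on $F^{-1}(\cX^\circ)$, we have $|\det dF|\leqslant(\delta/3)^4$.
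\end{proposition}
\begin{proof}
The functions $u_\sigma$ need not be twice differentiable, even on $\cX^\circ$. We therefore compare the two minimization problems at nearby points, rather than differentiating the equation of the barycenter.

\emph{Step 1: an inequality between quadratic forms.} By Lemma~\ref{lem:convexity}(b), each $u_\sigma$ is $C^1$ on $\cX^\circ$, with $|du_\sigma|<1$. By dominated convergence,
\begin{equation}\label{eq:critical}
 \sum_\sigma\mu_\sigma(x)\,du_\sigma|_{F(x)}=0\qquad\text{whenever }F(x)\in\cX^\circ.
\end{equation}
Fix $x\in F^{-1}(\cX^\circ)$ at which $F$ and all the functions $d(\cdot,\sigma x_0)$ are differentiable. Put $z:=F(x)$ and
\[
 L:=dF|_x,\qquad\theta_\sigma:=du_\sigma|_z,\qquad\text{and}\qquad\eta_\sigma:=d\bigl(d(\cdot,\sigma x_0)\bigr)|_x.
\]
For $\xi\in T_xM$ and small $t>0$, put $x_t:=\exp_x(t\xi)$, $z_t:=F(x_t)$, $v_t:=\exp_z^{-1}(z_t)$ and $v_t':=\exp_{z_t}^{-1}(z)$. Then $v_t/t\to L\xi$ and $v_t'/t\to-L\xi$. Apply \eqref{eq:second-order} at $z$ and at $z_t$. The linear terms vanish by \eqref{eq:critical}, which leaves
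\[
\begin{aligned}
 \sum_\sigma\mu_\sigma(x)\bigl(u_\sigma(z_t)-u_\sigma(z)\bigr)&\geqslant\frac12\sum_\sigma\mu_\sigma(x)\bigl(|v_t|^2-du_\sigma(v_t)^2\bigr)-Ct^3,\\
 \sum_\sigma\mu_\sigma(x_t)\bigl(u_\sigma(z)-u_\sigma(z_t)\bigr)&\geqslant\frac12\sum_\sigma\mu_\sigma(x_t)\bigl(|v_t'|^2-du_\sigma(v_t')^2\bigr)-Ct^3.
\end{aligned}
\]
Add these inequalities, divide by $t^2$ and let $t\to0$. By \eqref{eq:weights} and the Lipschitz bounds, the terms of each series are dominated by $C\mu_\sigma(x)$. We obtain
\begin{equation}\label{eq:limit}
 \sum_\sigma\mu_\sigma(x)\bigl(|L\xi|^2-\theta_\sigma(L\xi)^2\bigr)\leqslant\delta\sum_\sigma\mu_\sigma(x)\,\eta_\sigma(\xi)\,\theta_\sigma(L\xi).
\end{equation}
With $\nu_\sigma:=\mu_\sigma(x)/\sum_{\sigma'}\mu_{\sigma'}(x)$, define the nonnegative quadratic forms
\[
 H:=\sum_\sigma\nu_\sigma\theta_\sigma^2\quad\text{on }T_z\cX^\circ,\qquad\text{and}\qquad J:=\sum_\sigma\nu_\sigma\eta_\sigma^2\quad\text{on }T_xM.
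\]
They satisfy $\tr H<1$ and $\tr J\leqslant1$. By \eqref{eq:limit} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:forms}
 (I-H)(L\xi)\leqslant\delta\sqrt{H(L\xi)\,J(\xi)}\qquad\text{for every }\xi\in T_xM.
\end{equation}

\emph{Step 2: determinants.} We may assume that $L$ is invertible. As $I-H$ is positive definite, \eqref{eq:forms} shows that $L^*H$ and $J$ are positive definite. Choose a basis $(\xi_1,\dots,\xi_4)$ of unit volume which diagonalizes both. Hadamard's inequality for $L^*(I-H)$ in this basis, followed by \eqref{eq:forms}, gives
\[
 (\det L)^2\det(I-H)\leqslant\prod_{i=1}^4(I-H)(L\xi_i)\leqslant\delta^4\,|\det L|\sqrt{\det H\,\det J}.
\]
Since $\det J\leqslant4^{-4}$, Lemma~\ref{lem:determinant} yields
\[
 |\det L|\leqslant\frac{\delta^4}{16}\cdot\frac{\sqrt{\det H}}{\det(I-H)}\leqslant\frac{\delta^4}{81}.\qedhere
\]
\end{proof}

\subsection{The degree}

Let $M^\circ\subset M$ be the image of $F^{-1}(\cX^\circ)$. By \eqref{eq:regular}, $F$ induces a locally Lipschitz map $f:M^\circ\to Y^\circ$.

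\begin{lemma}\label{lem:onto}
The map $f$ is surjective.
\end{lemma}
\begin{proof}
Let $y\in Y^\circ$, and let $D\subset Y^\circ$ be a small closed ball about $y$. Let $\psi:Y\to\mathbb S^4$ be a map of degree one which sends the complement of $D$ to the south pole, and only $y$ to the north pole. By \eqref{eq:regular}, it lifts to $\cX^\circ$. Extend the lift by the south pole to a $\Pi$-invariant map $\widehat\psi:\cX\to\mathbb S^4$. This map is continuous, since the preimage of $D$ is at positive distance from $\cX\setminus\cX^\circ$.

As $\cX$ is contractible, any CW complex with a free cellular action of a group mapping to $\Pi$ has an equivariant map to $\cX$, unique up to equivariant homotopy. For the universal cover of a $K(\Pi,1)$, composition with $\widehat\psi$ gives a map $\Psi:K(\Pi,1)\to\mathbb S^4$. Uniqueness for the inclusion $\mathbb H^4\subset\cX$ shows that $Y\to K(\Pi,1)\to\mathbb S^4$ is homotopic to $\psi$, so $\Psi_*[Y]_\Pi=[\mathbb S^4]$. Uniqueness for $F$ shows that $M\to K(\Pi,1)\to\mathbb S^4$ is homotopic to the map induced by $\widehat\psi\circ F$.

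Since $\rho_*[M]=[Y]_\Pi$, this last map has degree one. It therefore attains the north pole, which means that $y\in f(M^\circ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
The area formula, Lemma~\ref{lem:onto} and Proposition~\ref{prop:jacobian} give
\[
 \Vol(Y)=\Vol(Y^\circ)\leqslant\int_{M^\circ}|\det df|\,dV_g\leqslant(\delta/3)^4\Vol(M,g).
\]
Let $\delta\downarrow3$. The value of $\Vol(Y)$ is given by \eqref{eq:GB}.
\end{proof}

\begin{corollary}\label{cor:inequality}
Let $M$ be as in Theorem~\ref{thm:volume}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M$ admits an Einstein metric, then $(2\chi+3\tau)(M)\geqslant2\chi(Y)$.
\item If $M$ admits a metric whose Ricci eigenvalues all lie within $\frac{|\lambda|}{20}$ of a constant $\lambda$, then $(2\chi+3\tau)(M)\geqslant\frac85\chi(Y)$.
\end{enumerate}
\end{corollary}
\begin{proof}
A metric with $\Ric\geqslant0$ could be rescaled to have arbitrarily small volume, contradicting Theorem~\ref{thm:volume}. So $\lambda<0$ in both cases.

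In (i), rescale to $\lambda=-3$. The integrand of \eqref{eq:GB} is then at least $6$, and Theorem~\ref{thm:volume} gives the result.

In (ii), rescale so that $\frac{21}{20}\lambda=-3$. The Ricci eigenvalues then lie in $[-3,-\frac{27}{10}]$, so $S_g^2\geqslant(\frac{54}{5})^2$ and $|\Ric_g^\circ|^2\leqslant4(\frac3{20})^2$. The integrand of \eqref{eq:GB} is at least $4.86-0.045>\frac{24}{5}$, and we conclude in the same way.
\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{Theorem 1.1} and first consequences}\label{sec:proof}

\subsection{The manifolds \texorpdfstring{$M_w$}{Mw}}

Recall the integers $n'$, $r$ and $e$ of Section~\ref{sec:setup}, and the integer $s$ of Proposition~\ref{prop:dissolution}. Put
\[
 d_0:=r-1+2rn',\qquad d_1:=d_0+s+e,\qquad\text{and}\qquad c:=4d_1+4.
\]
Let $p\geqslant c$ and $q\geqslant p+c$, and let $m\geqslant1$ be the largest integer with $me+d_0+s\leqslant p$. By \eqref{eq:covers},
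\begin{equation}\label{eq:choice}
 \chi(Y_m)=2me>2p-2d_1.
\end{equation}

Given a word $w$, form the connected sum of $Y_m$ with $2r$ copies of $Q_w$. Its fundamental group is the free product of $\Gamma_m$ and $2r$ copies of $B_w$. Write $w_i,w_i'$, $1\leqslant i\leqslant r$, for the copies of the element $w$. Let $M_w'$ be the result of surgery, with any framings, on $r$ disjoint circles representing $\gamma_i^{-1}w_iw_i'$. Finally, set
\begin{equation}\label{eq:Mw}
 M_w:=M_w'\#X_{p',q'},\qquad\text{where}\qquad p':=p-me-d_0\quad\text{and}\quad q':=q-me-d_0.
\end{equation}
Both $p'$ and $q'$ are at least $s$.

Only finitely many data are fixed here, namely triangulations of $Y_m$ and $X_{p',q'}$ and edge loops representing the $\gamma_i$. Connected sums, and handle attachments along circles given by words, are carried out algorithmically on triangulations, exactly as in Markov's theorem \cite{Mar58,BHP68}. So $w\mapsto M_w$ is computable.

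\begin{proof}[Proof of Theorem~\ref{thm:family}]
By construction, $\pi_1(M_w)$ is the group $\Pi$ of \eqref{eq:Pi}, with $Y=Y_m$ and $(B,b)=(B_w,w)$.

\emph{(a)} In a finite quotient of $\Pi$, each copy of $B_w$ has trivial image, by Lemma~\ref{lem:groups}. So do the $\gamma_i$, and they generate $\Gamma_m$. Thus $\Pi$ has no nontrivial finite quotient. In particular $H_1(M_w;\mathbb Z)=0$, so the cohomology of $M_w$ is torsion-free and its ring structure is determined by the intersection form. By Lemma~\ref{lem:markov} and \eqref{eq:covers},
\[
 \chi(M_w')=2me+4rn'+2r\qquad\text{and}\qquad\tau(M_w')=0,
\]
so $b_2^\pm(M_w')=me+d_0$. By \eqref{eq:Mw}, the intersection form of $M_w$ is odd and indefinite, of type $(p,q)$. It is therefore isomorphic to that of $X_{p,q}$.

\emph{(b)} Let $w=1$. Then $Q_w$ is simply connected. The surgery circles are homotopic, hence isotopic, to circles representing the $\gamma_i$ in the summand $Y_m$. So $M_w$ is the connected sum of some $V_m$, of $2r$ copies of $Q_w$, and of $X_{p',q'}$. Since $p',q'\geqslant s\geqslant1$, Proposition~\ref{prop:dissolution}, Lemma~\ref{lem:markov} and \eqref{eq:absorb} give $M_w\approx X_{p,q}$.

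\emph{(c)} Let $w\neq1$ in $G$. Then $w\neq1$ in $B_w$, by Lemma~\ref{lem:groups}. The traces of the connected sums and of the surgeries form a bordism over $K(\Pi,1)$ from $M_w$ to the disjoint union of $Y_m$, of the copies of $Q_w$, and of $X_{p',q'}$. The class of each $Q_w$ vanishes by Lemma~\ref{lem:markov}, and that of $X_{p',q'}$ vanishes because it is simply connected. Hence the image of $[M_w]$ in $H_4(\Pi;\mathbb Z)$ is $[Y_m]_\Pi$.

The same holds for any closed $4$-manifold $M$ homotopy equivalent to $M_w$, with the induced orientation. If $M$ had an Einstein metric, Corollary~\ref{cor:inequality}(i) and \eqref{eq:choice} would give
\[
 4+5p-q=(2\chi+3\tau)(M)\geqslant2\chi(Y_m)>4p-4d_1.
\]
This says that $q-p<c$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k\geqslant c$, and apply Theorem~\ref{thm:family} with $(p,q)=(k,2k+1)$. By \cite[Theorem~1.1]{Ozu26}, the manifold $X_{k,2k+1}$ admits an Einstein metric. Hence
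\begin{equation}\label{eq:reduction}
 M_w\ \text{admits an Einstein metric}\quad\Longleftrightarrow\quad w=1\ \text{in }G.
\end{equation}
An algorithm as in the statement would thus solve the word problem of $G$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:family}(c), it is equally undecidable whether a closed $4$-manifold is homeomorphic, or homotopy equivalent, to an Einstein $4$-manifold.
\end{remark}

\subsection{Obstructions}

\begin{corollary}\label{cor:obstructions}
The set of triangulated closed $4$-manifolds without Einstein metrics is not recursively enumerable. If ZFC is consistent, some triangulated closed $4$-manifold has no Einstein metric, although ZFC does not prove this.
\end{corollary}
\begin{proof}
The words equal to $1$ in $G$ form a recursively enumerable set which is not recursive. Its complement is therefore not recursively enumerable, and \eqref{eq:reduction} gives the first statement.

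Let $\mathcal P$ be the set of words $w$ for which ZFC proves that $M_w$ has no Einstein metric. It is recursively enumerable. If $w=1$, then ZFC proves this equality, and it proves \eqref{eq:reduction}, so $w\notin\mathcal P$ by consistency. Thus $\mathcal P$ is contained in the set of nontrivial words, and it cannot be the whole set.
\end{proof}

\subsection{Pinched Ricci curvature and Ricci solitons}

\begin{corollary}\label{cor:pinched}
No algorithm decides whether a triangulated closed $4$-manifold admits a metric whose Ricci eigenvalues lie within $\frac{|\lambda|}{20}$ of some constant $\lambda$. No algorithm decides whether it admits a Ricci soliton.
\end{corollary}
\begin{proof}
Take $(p,q)=(k,2k+1)$ with $k\geqslant4c$. If $w=1$, the Einstein metric on $M_w$ has both properties. Let $w\neq1$. A pinched metric as in the statement would give, by Corollary~\ref{cor:inequality}(ii) and \eqref{eq:choice},
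\[
 3k+3>\tfrac85(2k-2d_1),\qquad\text{that is,}\qquad k<16d_1+15<4c,
\]
a contradiction. A steady or expanding soliton on a closed manifold is Einstein \cite{Ive93}. A shrinking soliton has finite fundamental group \cite{Wyl08}, whereas $\Pi$ contains $\Gamma_m$.
\end{proof}

\section{Further questions}\label{sec:questions}

Theorem~\ref{thm:main} concerns the class of all closed $4$-manifolds. Our proof leaves three natural restrictions of the problem open.

First, the manifolds in Theorem~\ref{thm:family}(c) have infinite fundamental group, and nothing here rules out an effective classification in the simply connected case.

\begin{question}
Is there an algorithm which decides whether a closed $4$-manifold, known to be simply connected, admits an Einstein metric?
\end{question}

Second, we need $|\tau|\geqslant c$. The surgeries and stabilizations raise the left-hand side of \eqref{eq:obstruction} by a bounded amount, and only the signature compensates for this. This is why we use the non-spin family of \cite{Ozu26}. We do not know whether the problem is undecidable among manifolds with the cohomology ring of $\#_k(\mathbb S^2\times\mathbb S^2)$.

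Third, our negative instances exclude every sign of $\lambda$, but the metrics we use on the positive instances have $\lambda>0$. The problem restricted to $\lambda<0$ would be undecidable as soon as a single manifold $X_{p,q}$ with $p\geqslant c$ and $q\geqslant p+c$ carries such a metric.

Finally, an analogue of Theorem~\ref{thm:main} in a dimension at least five would require a closed manifold of that dimension without Einstein metrics, and none is known.

\appendix

\section{Auxiliary estimates}\label{sec:appendix}

\subsection{Distance functions}

\begin{lemma}\label{lem:convexity}
Let $\cX$ and $\cX^\circ$ be as in Section~\ref{sec:volume}. Let $y\in\cX$, and put $u:=\log\cosh d(\cdot,y)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along every unit-speed geodesic of $\cX$, we have $u''\geqslant\cosh^{-2}d(\cdot,y)$ in the sense of distributions.
\item The function $u$ is $C^1$ on $\cX^\circ$, with $|du|<1$. If the ball of radius $\varepsilon\leqslant1$ about $z$ lies in $\cX^\circ$, then, for $v\in T_z\cX^\circ$ with $|v|<\varepsilon$ and a universal constant $C$,
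\begin{equation}\label{eq:second-order}
 u(\exp_zv)\geqslant u(z)+du(v)+\tfrac12\bigl(|v|^2-du(v)^2\bigr)-C|v|^3.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\phi(t)$ be the value of $\cosh d(\cdot,y)$ along the geodesic. The CAT$(-1)$ inequality gives $\phi(t+t')+\phi(t-t')\geqslant2\cosh(t')\,\phi(t)$, since equality holds in $\mathbb H^2$. So $\phi''\geqslant\phi$, and
\[
 u''=\frac{\phi''}{\phi}-\Bigl(\frac{\phi'}{\phi}\Bigr)^2\geqslant1-\tanh^2d(\cdot,y).
\]

(b) If $y\in\cX^\circ$, then $u$ is smooth near $y$, and \eqref{eq:second-order} at $z=y$ is its Taylor expansion. Let $z\neq y$, put $R:=d(z,y)$, and let $\mathbf n$ be the initial unit tangent vector of the geodesic from $z$ to $y$. Define $\theta(v):=-\tanh R\,\langle\mathbf n,v\rangle$. The law of cosines in a CAT$(-1)$ space \cite[Proposition~II.1.7]{BH99} gives
\[
 \cosh d(\exp_zv,y)\geqslant\cosh R\,\Bigl(\cosh|v|+\frac{\sinh|v|}{|v|}\,\theta(v)\Bigr).
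\]
Taking logarithms and expanding gives \eqref{eq:second-order} with $\theta$ in place of $du$. The constant is universal because $|\theta|<1$.

For a bound in the other direction, choose a point $y'\neq z$ close to $z$ on the geodesic to $y$. Then $d(\exp_zv,y)\leqslant d(\exp_zv,y')+d(y',y)=R-\langle\mathbf n,v\rangle+O(|v|^2)$. Hence $u$ is differentiable at $z$, with $du=\theta$. Geodesics of $\cX$ depend continuously on their endpoints, so $du$ is continuous.
\end{proof}

\subsection{A determinant inequality}

The following is the four-dimensional case of the algebraic inequality of \cite[Appendix~B]{BCG95}. We include a short proof.

\begin{lemma}\label{lem:determinant}
Every nonnegative symmetric $4\times4$ matrix $H$ with $\tr H\leqslant1$ satisfies
\[
 \det(I-H)\geqslant\tfrac{81}{16}\sqrt{\det H}.
\]
\end{lemma}
\begin{proof}
Raising an eigenvalue until the trace is one does not increase the left-hand side or decrease the right-hand side. So assume that $\tr H=1$. Let $e_1=1,e_2,e_3,e_4$ be the elementary symmetric functions of the eigenvalues, and put $t:=\sqrt{e_4}$. The inequalities of Maclaurin and Newton give $6t\leqslant e_2\leqslant\frac38$ and $e_3\leqslant\frac49e_2^2$. Since $x-\frac49x^2$ increases on $[0,\frac38]$ and $t\leqslant\frac1{16}$, we get
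\[
 \det(I-H)=e_2-e_3+e_4\geqslant6t-16t^2+t^2\geqslant\Bigl(6-\frac{15}{16}\Bigr)t=\frac{81}{16}\,t.\qedhere
\]
\end{proof}

\end{document}
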